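\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}

\title{Optimal Semi-Streaming Algorithms for Sparse Packing Programs\\ and Weighted Hypergraph Matchings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the best approximation ratio that a single-pass semi-streaming algorithm can achieve for packing linear programs with at most $r$ nonzeros per column. For every $r\ge2$ it is $1/\alpha_r$, where
\[
\alpha_r=\inf_{\rho>1}\frac{(\rho+r-1)\ln\rho}{\rho-1}.
\]
Thus $\alpha_2=2$, $\alpha_3\approx2.746$, and $\alpha_r=\ln r+\ln\ln r+1+o(1)$. Our algorithm is deterministic, allows arbitrary weights and coefficients, and is $\frac1{\alpha_r+\eps}$-approximate using $O(n\log^2n)$ bits, where $n$ is the number of constraints. Any randomized algorithm that is better by a constant needs $n^{1+\Omega(1/\log\log n)}$ bits, even on unweighted instances.

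The same ratio is optimal for two integral problems in hypergraphs of rank $r$: maximum weight matching when codegrees are bounded, and maximum weight $b$-matching when capacities are large. The previous streaming guarantee for weighted hypergraph matching was $1/r$. For $r=2$ our bounds recover the ratio of the Paz--Schwartzman algorithm and the recent theorem of Assadi, Jiang and Xiang that it is optimal.
\end{abstract}

\section{Introduction}

In a \emph{packing linear program} we choose nonnegative amounts of weighted items, subject to capacities on $n$ resources, so as to maximize the total weight. The program is \emph{$r$-sparse} if each item uses at most $r$ resources. Fractional matching and generalized assignment are $2$-sparse. Fractional matching in hypergraphs of rank $r$, and routing on paths with at most $r$ links, are $r$-sparse. We study these programs in the single-pass semi-streaming model \cite{FKMSZ}, in which items arrive in an arbitrary order and memory is nearly linear in $n$.

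Our starting point is the work of Ferdous, Samineni, Pothen, Halappanavar and Krishnamoorthy \cite{FSPHK} on weighted $k$-disjoint matchings. They write that problem as a $3$-sparse program and extend the local ratio algorithm of Paz and Schwartzman \cite{PS} to get the ratio $\frac1{3+\eps}$. The same method gives $\frac1{r+\eps}$ for hypergraphs of rank $r$ \cite{RFPUS}. For graphs nothing better is possible: Assadi, Jiang and Xiang \cite{AJX1,AJX2} recently proved that one pass cannot beat $1/2$. This leaves the question of what one pass can achieve when an item uses three or more resources. We answer it for every $r$.

\paragraph{Algorithmic Contributions}
We give a deterministic primal-dual algorithm with ratio $\frac1{\alpha_r+\eps}$ for all $r$-sparse packing programs (Theorem~\ref{thm:lp}). Local ratio keeps one number for each resource. We keep a monotone function on the possible values of its dual variable, and raise this function on a short window whenever an item is stored.

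An edge coloring argument then gives the same ratio for integral matchings in hypergraphs of bounded codegree, measured against the integral optimum (Theorem~\ref{thm:codeg}). This includes $k$-disjoint matchings with color-dependent weights, where the ratio improves from $1/3$ to about $1/2.746$. We also obtain the ratio $\frac{1}{\alpha_r+\eps}$ for hypergraph $b$-matchings with large capacities (Theorem~\ref{thm:b}).

\begin{center}
\begin{tabular}{lccccc}
\toprule
$r$ & 2 & 3 & 4 & 10 & $r\to\infty$\\
\midrule
Factor lost by local ratio & 2 & 3 & 4 & 10 & $r$\\
Optimal factor $\alpha_r$ & 2 & 2.746 & 3.219 & 4.560 & $\ln r+\ln\ln r+1+o(1)$\\
\bottomrule
\end{tabular}
\end{center}

\paragraph{A Matching Lower Bound}
We prove that all three theorems are optimal (Theorem~\ref{thm:lb}). The hard instances are unweighted $r$-partite hypergraphs in which two edges share at most one vertex. The bound is unconditional and allows randomization and unlimited running time. We are not aware of an earlier single-pass lower bound above $2$ for these problems.

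\section{Preliminaries}

\paragraph{Notation}
We write $[t]=\{1,\dots,t\}$ and $\alpha(\rho)=(\rho+r-1)\ln\rho/(\rho-1)$, so that $\alpha_r=\inf_{\rho>1}\alpha(\rho)\ge2$. The parameters $r$ and $\eps$ are constants, and $O(\cdot)$ may hide dependence on them.

\paragraph{Packing Programs}
After scaling the capacities to one, the program and its dual are
\begin{align*}
\mathsf{(P)}\qquad&\max\ \textstyle\sum_e w_ex_e\quad\text{s.t.}\quad \sum_eA_{ve}x_e\le1\ \ \forall v\in[n],\quad x\ge0,\\
\mathsf{(D)}\qquad&\min\ \textstyle\sum_v y_v\quad\text{s.t.}\quad \sum_vA_{ve}y_v\ge w_e\ \ \forall e,\quad y\ge0.
\end{align*}
Here $w_e>0$ and $A_{ve}\ge0$. We write $v\in e$ if $A_{ve}>0$. Each column $e$ has between one and $r$ such rows.

\paragraph{Hypergraph Matchings}
A hypergraph has \emph{rank $r$} if its edges have at most $r$ vertices. When $A$ is its incidence matrix, the solutions of $\mathsf{(P)}$ are its \emph{fractional matchings}. The \emph{codegree} of two vertices is the number of edges that contain both. The hypergraph is \emph{linear} if all codegrees are at most one. A \emph{$b$-matching} is a set of edges that covers each vertex $v$ at most $b_v$ times. We use the following form of the Pippenger--Spencer theorem.

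\begin{fact}[\cite{PiSp,Kahn}]\label{fact:col}
For all $s$ and $\gamma>0$ there are $\delta>0$ and $\Delta_0$ such that the following holds for $\Delta\ge\Delta_0$. Every $s$-uniform hypergraph with degrees at most $\Delta$ and codegrees at most $\delta\Delta$ has a proper edge coloring with at most $(1+\gamma)\Delta$ colors.
\end{fact}

\begin{corollary}\label{cor:round}
For all $r$ and $\gamma>0$ there is $\delta>0$ with the following property. If $x$ is a fractional matching in a weighted hypergraph of rank $r$, and $\sum_{e\ni u,v}x_e\le\delta$ for all $u\ne v$, then some matching in the support of $x$ has weight at least $(1-\gamma)\sum_ew_ex_e$.
\end{corollary}

\begin{proof}
Take $\lfloor\Delta x_e\rfloor$ copies of each edge $e$, and pad each copy to size $r+1$ with new vertices of its own. Color the copies by Fact~\ref{fact:col}, applied with $\gamma/2$. For large $\Delta$ the heaviest color class has the required weight.
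\end{proof}

\paragraph{Semi-Streaming Model}
The columns, each with its weight and nonzero entries, are read once in an adversarial order. At the end the algorithm outputs a feasible solution supported on columns of the stream. All input numbers are binary fractions with $O(\log n)$ bits. In particular, the ratios $w_e/A_{ve}$ lie in a known range $[n^{-O(1)},n^{O(1)}]$.

\section{Related Work}

\paragraph{Matchings in the Semi-Streaming Model}
Paz and Schwartzman \cite{PS} obtained the ratio $\frac1{2+\eps}$ for weighted matchings, and Ghaffari and Wajc \cite{GW} gave a primal-dual analysis. The method was extended to $b$-matchings \cite{HS}, to $k$-disjoint matchings \cite{FSPHK}, and to hypergraphs \cite{RFPUS}. General packing programs have been approximated within $1-\eps$ using many passes; see \cite{BKS}.

\paragraph{Online Fractional Packing}
Exponential prices give logarithmic competitive ratios for online packing \cite{BN}. Tr\"obst and Udwani \cite{TU} proved that $(1-o(1))/\ln r$ is the right competitive ratio for online fractional hypergraph matching as $r\to\infty$, also for weighted edges with free disposal. So the logarithmic order of our fractional guarantee is familiar. We use their exponential prices, and the device of keeping a load for each weight level, which comes from the free disposal literature \cite{DHKMY}. The new step is to raise loads only on a window above a saturated level, in the manner of local ratio. This removes all loss due to weights and coefficients. Online impossibility results do not apply to streaming algorithms, which may store many conflicting items and choose among them at the end.

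\paragraph{Lower Bounds}
Goel, Kapralov and Khanna \cite{GKK} introduced streaming lower bounds based on the Ruzsa--Szemer\'edi graphs of Fischer et al.\ \cite{FLNRRS}. After improvements by Kapralov \cite{Kap}, the case $r=2$ was settled in \cite{AJX1,AJX2}. Our lower bound follows the plan of these last two papers. We take from them the phases with hidden indices, the labeling of vertices by gambler's ruin walks, the matching of vertices at their maxima, and the random delays. Their construction pairs each walk with its mirror image. This has no direct analogue for $r\ge3$, where the way in which walks must compensate each other depends on which of them have already been absorbed. We handle this by letting the vertices range over all adaptive rules for turning random digits into steps.

\paragraph{The Constant $\alpha_r$}
Vovk and Wang \cite{VW} showed that $\alpha_r$ is the smallest factor by which the harmonic mean of $r$ arbitrarily dependent p-values must be multiplied to give a valid p-value. The extremal dependence behind their result is due to Wang and Wang \cite{WW} and to Wang, Peng and Yang \cite{WPY}. We use it in Lemma~\ref{lem:mix} to decide which vertices the optimal matching joins.

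\section{A Primal-Dual Approach}\label{sec:alg}

We first describe the idea. For each row $v$ and each level $\lambda>0$ we keep a \emph{height} $h_v(\lambda)$. It records how much stored evidence there is that the final dual variable $y_v$ is at least $\lambda$. The levels at which the height has reached a limit $K$ are \emph{saturated}, and they form an interval $(0,\sigma_v]$. A new column first pays the saturated levels of its rows, as in local ratio. If a residual weight $D$ remains, each of its rows opens a window of levels just above $\sigma_v$, long enough to pay for $D$ alone. The column is stored if the total price of these windows is below $D$.

The parameters are a rational number $q>1$, an integer $K\ge1$, and a small rational $\eta>0$. Put
\[
\rho=q^K,\qquad a=\frac1{\rho+r-1},\qquad g(h)=a\,q^{\lfloor h\rfloor},\qquad f(h)=\frac{q^{\lfloor h\rfloor}-1}{\rho-1}=\frac{g(h)-a}{1-ra}.
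\]
The \emph{price} of a level with height $h$ is $g(h)$. We fix a grid of $B=O(\log n)$ positive numbers, each with $O(\log n)$ bits, in which consecutive points differ by a factor at most $1+\eta$. It spans all the intervals $[\eta w_e/A_{ve},\,w_e/A_{ve}]$. Heights are constant on the $B$ cells into which the grid cuts the levels, and are zero above the grid. The \emph{step} $s_e$ of a column is the power of two with $\frac12<s_e\max_vA_{ve}\le1$.

\begin{center}
\fbox{\begin{minipage}{0.92\textwidth}
\textbf{Algorithm 1} (Semi-streaming packing)

\smallskip
\emph{Initialization.} Set $H=\emptyset$, and $h_v\equiv0$ for all rows $v$.

\smallskip
\emph{Streaming phase.} For each column $e$:
\begin{enumerate}\itemsep0pt
\item For $v\in e$ let $\sigma_v=\sup\{\lambda:h_v(\lambda)\ge K\}$, or $0$ if there is no such $\lambda$.
\item Let $D=w_e-\sum_{v\in e}A_{ve}\sigma_v$. If $D\le\eta w_e$, discard $e$.
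\item For $v\in e$ let $I_v=(\sigma_v,\sigma'_v]$, where $\sigma'_v$ is $\sigma_v+D/A_{ve}$ rounded up to the grid.
\item Let $P=\sum_{v\in e}A_{ve}\int_{I_v}g(h_v(\lambda))\,d\lambda$. If $P\ge D$, discard $e$.
\item Add $e$ to $H$. For each $v\in e$, increase $h_v$ by $s_eA_{ve}$ on $I_v$.
\end{enumerate}
\emph{Post-processing.} Solve $\mathsf{(P)}$ restricted to the columns in $H$.
\end{minipage}}
\end{center}

\subsection{Analysis of the Algorithm}

Each update adds the same amount, at most one, on an interval that begins where the saturated levels end. Hence $\min\{h_v,K\}$ remains non-increasing in $\lambda$, and $h_v<K+1$. It follows that $0\le f(h_v)\le1$, and that $f(h_v)=1$ on $(0,\sigma_v]$. In step 3 we have $\eta w_e<A_{ve}\sigma_v+D\le w_e$. So the rounding is well defined, and
\begin{equation}\label{eq:window}
D\le A_{ve}|I_v|\le D+\eta w_e.
\end{equation}
Define
\[
\mu=\frac{q(q-1)}{a(\rho-1)},\qquad R=(K+1)\mu,\qquad \beta=1-\eta\max\Big\{1,\frac r{\rho-1}\Big\}.
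\]
Fix $\rho_0>1$ with $\alpha(\rho_0)<\alpha_r+\eps/2$. If $q\to1$ and $K=\lceil\ln\rho_0/\ln q\rceil$, then $R\to\alpha(\rho_0)$. We can therefore choose $q$ and then $\eta$ so that $\beta>0$ and
\begin{equation}\label{eq:param}
2\le R/\beta\le\alpha_r+\eps/2,
\end{equation}
with $K$ as large as we wish. The lower bound holds because $q-1\ge\ln q$ gives $R\ge\alpha(\rho)$.

\subsubsection{Dual Feasibility}

Let $\phi_v=\int_0^\infty f(h_v(\lambda))\,d\lambda$ at the end of the stream. These values pay for the columns that were not stored.

\begin{lemma}\label{lem:discard}
Every discarded column $e$ satisfies $\sum_vA_{ve}\phi_v\ge\beta w_e$.
\end{lemma}

\begin{proof}
Heights never decrease, so it suffices to use the heights at the arrival of $e$. The saturated levels contribute $\sum_vA_{ve}\sigma_v=w_e-D$. This settles the case that $e$ is discarded in step 2. If $e$ is discarded in step 4, then by \eqref{eq:window} the windows contribute a further
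\[
\frac{P-a\sum_{v\in e}A_{ve}|I_v|}{1-ra}\ge\frac{D-ra(D+\eta w_e)}{1-ra}=D-\frac{r\eta}{\rho-1}\,w_e .\qedhere
\]
\end{proof}

\subsubsection{Approximation Ratio}

We now bound $\phi$ in terms of any dual solution for the stored columns. The slack variables $z_e$ will be needed in Section~\ref{sec:int}.

\begin{lemma}\label{lem:key}
Let $y,z\ge0$ satisfy $\sum_vA_{ve}y_v+z_e\ge w_e$ for all $e\in H$. Then
\[
\sum_v\max\{y_v,\phi_v\}\le R\sum_vy_v+\mu\sum_{e\in H}s_ez_e .
\]
This holds for any choice of positive steps with $s_eA_{ve}\le1$.
\end{lemma}

\begin{proof}
Consider a column $e$ at the moment it is stored. We claim that
\begin{equation}\label{eq:cover}
\sum_{v\in e}A_{ve}\,\big|I_v\cap(0,y_v]\big|+z_e\ge D>P .
\end{equation}
If $I_v\subseteq(0,y_v]$ for some $v$, this follows from \eqref{eq:window}. Otherwise $|I_v\cap(0,y_v]|\ge y_v-\sigma_v$ for every $v\in e$, and it follows from the hypothesis and the definition of $D$.

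Let $G(h)=\int_0^ha\,q^{\lfloor t\rfloor-1}dt$. If $h\le h'\le h+1$, then $G(h')-G(h)\le(h'-h)\,g(h)$. Hence storing $e$ increases $\sum_v\int_0^\infty G(h_v)\,d\lambda$ by at most $s_eP$. By \eqref{eq:cover}, it increases $\sum_v\int_0^{y_v}h_v\,d\lambda$ by at least $s_eP-s_ez_e$. Summing over $H$ gives, for the final heights,
\begin{equation}\label{eq:sum}
\sum_v\int_{y_v}^\infty G(h_v)\,d\lambda\le\sum_v\int_0^{y_v}\big(h_v-G(h_v)\big)\,d\lambda+\sum_{e\in H}s_ez_e .
\end{equation}
A geometric sum shows that $\mu G(\lfloor h\rfloor)=f(h)$, so $\mu G\ge f$. Since $a\rho\le1$, the function $h-G(h)$ is non-decreasing on $[0,K+1]$. It is therefore at most $K+1-G(K)=K+1-1/\mu$ there. Multiplying \eqref{eq:sum} by $\mu$ yields
\[
\sum_v\int_{y_v}^\infty f(h_v)\,d\lambda\le(R-1)\sum_vy_v+\mu\sum_{e\in H}s_ez_e .
\]
Finally, $f\le1$ implies $\max\{y_v,\phi_v\}\le y_v+\int_{y_v}^\infty f(h_v)\,d\lambda$.
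\end{proof}

\subsubsection{Time and Space Complexity}

A column takes $O(\log n)$ arithmetic operations. Each stored column raises some height by more than $1/2$ on at least one cell. Thus $|H|\le2(K+1)nB=O(n\log n)$. Every stored number has $O(\log n)$ bits. In the post-processing we use a multiplicative weights solver \cite{Young}, which comes within any constant relative error in polynomial time and keeps $O(1)$ words per row and column.

\begin{theorem}\label{thm:lp}
For all $r\ge2$ and $\eps>0$, Algorithm 1 is a deterministic single-pass $\frac1{\alpha_r+\eps}$-approximation algorithm for $r$-sparse packing programs. It runs in polynomial time and uses $O(n\log^2n)$ bits.
\end{theorem}

\begin{proof}
Let $y$ be an optimal dual solution for the columns in $H$, and put $\hat y_v=\max\{y_v,\phi_v\}/\beta$. By Lemma~\ref{lem:discard}, $\hat y$ is feasible for $\mathsf{(D)}$. By Lemma~\ref{lem:key} with $z=0$, its cost is at most $(R/\beta)\sum_vy_v$. By duality and \eqref{eq:param}, the optimum of $\mathsf{(P)}$ is at most $\alpha_r+\eps/2$ times the optimum on $H$. The remaining $\eps/2$ absorbs the error of the solver.
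\end{proof}

\section{An Edge Coloring Based Approach to Integral Solutions}\label{sec:int}

The program $\mathsf{(P)}$ has integrality gap close to $r$ even on linear hypergraphs, as projective planes show. So we cannot round an arbitrary fractional matching. Instead we use Lemma~\ref{lem:key} to find a fractional matching that is small on every edge outside one fixed matching. Such solutions can be rounded with almost no loss.

\begin{lemma}\label{lem:mixed}
For all $r,c$ and $0<\gamma<1$ there is $\tau>0$ with the following property. Consider a weighted hypergraph of rank $r$ with codegrees at most $c$, a matching $M$, and a fractional matching $x$ with $x_e\le\tau$ for all $e\notin M$. Then some matching has weight at least $(1-\gamma)^3\sum_ew_ex_e$.
\end{lemma}

\begin{proof}
Call the edges outside $M$ \emph{light}. Select each $e\in M$ independently with probability $(1-\gamma)x_e$, and let $U$ be the set of vertices left uncovered. For each $v$, the probability $\Pr[v\in U]$ is at least $\gamma$, and at least the total value of $x$ on the light edges at $v$. For a light edge $e$ put
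\[
X_e=(1-\gamma)\,x_e\,\frac{\mathbf 1[e\subseteq U]}{\Pr[e\subseteq U]} .
\]
Then $\E X_e=(1-\gamma)x_e$ and $X_e\le\tau':=\tau\gamma^{-r}$.

Fix a vertex $v$ and condition on $v\in U$. The \emph{load} $\sum_{e\ni v}X_e$ has mean at most $1-\gamma$. Say that two light edges at $v$ are \emph{linked} if both meet one edge of $M$ that avoids $v$. Each light edge at $v$ is linked to at most $r^2c$ edges, and unlinked edges have independent values. So any part of the sum that defines the load has variance at most $(r^2c+1)\tau'$.

Now condition further on $e\subseteq U$, for one light edge $e\ni v$. The edges linked to $e$ contribute at most $r^2c\tau'$, which is below $\gamma/2$ for small $\tau$. The joint law of the other terms does not change. By Chebyshev's inequality the load exceeds one with probability at most $4(r^2c+1)\tau'/\gamma^2$, which is below $\gamma/r$ for small $\tau$.

Reset $X_e$ to zero whenever a vertex of $e$ has load above one. Now $X$ is a fractional matching on $U$, with $\E X_e\ge(1-\gamma)^2x_e$ and $\sum_{e\ni u,v}X_e\le c\tau'$ for all $u\neq v$. Round it by Corollary~\ref{cor:round} and add the selected edges of $M$. The expected weight is at least $(1-\gamma)^3\sum_ew_ex_e$.
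\end{proof}

\begin{theorem}\label{thm:codeg}
For all constants $r,c$ and $\eps>0$, maximum weight matching in hypergraphs of rank $r$ with codegrees at most $c$ has a deterministic single-pass $\frac1{\alpha_r+\eps}$-approximation algorithm that uses $O(n\log^2n)$ bits.
\end{theorem}

\begin{proof}
Run the streaming phase of Algorithm 1, in which now $s_e=1$. Output a heaviest matching of $H$, found by exhaustive search.

Let $M^*$ be an optimal matching of the whole input. Consider fractional matchings of $H$ with $x_e\le1/(K+1)$ for all $e\notin M^*$, and let $Z$ be their maximum weight. By duality there are $y,z\ge0$ as in Lemma~\ref{lem:key}, with $z_e=0$ for $e\in M^*$ and
\[
Z=\sum_vy_v+\frac1{K+1}\sum_{e\in H}z_e .
\]
The stored edges of $M^*$ are covered by $y$, and the discarded ones by $\phi/\beta$. Hence Lemma~\ref{lem:key} gives
\[
w(M^*)\le\frac1\beta\sum_v\max\{y_v,\phi_v\}\le\frac R\beta\,Z .
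\]
Choose $\gamma$ small in terms of $\eps$, and $K$ so large that $1/(K+1)\le\tau$. Lemma~\ref{lem:mixed}, applied to $H$ and $M^*\cap H$, gives a matching in $H$ of weight at least $(1-\gamma)^3Z$. Now use \eqref{eq:param}.
\end{proof}

In the problem of \cite{FSPHK} we seek $k$ pairwise disjoint matchings in a simple graph. Suppose more generally that placing edge $e$ in matching $i$ earns $w(e,i)$, and that the pairs $(e,i)$ arrive in any order.

\begin{corollary}
This problem has a deterministic single-pass $\frac1{\alpha_3+\eps}$-approximation algorithm that uses $O(nk\log^2n)$ bits, for every $k\le n$.
\end{corollary}

\begin{proof}
Represent the pair $(e,i)$, where $e=uv$, by the triple $\{(u,i),(v,i),e\}$. These triples form a linear hypergraph whose matchings are the feasible solutions. A row lies in at most $(K+1)B$ stored triples, since each raises its height by one on some cell. So $O(nk\log n)$ triples are stored. We keep heights only for rows that they touch.
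\end{proof}

With large capacities we need neither a codegree bound nor exhaustive search.

\begin{theorem}\label{thm:b}
For all $r$ and $\eps>0$ there is $b_0$ such that the following holds. Maximum weight $b$-matching in hypergraphs of rank $r$, with all $b_v\ge b_0$ and parallel edges allowed, has a single-pass polynomial time algorithm with expected ratio $\frac1{\alpha_r+\eps}$ that uses $O(\sum_vb_v\log^2n)$ bits.
\end{theorem}

\begin{proof}
Run the streaming phase with $A_{ve}=1/b_v$ and $s_e=(K+1)/2$, which is allowed if $b_0\ge K+1$. Vertex $v$ then lies in at most $2b_vB$ stored edges. Let $(y,z)$ be an optimal dual solution of $\mathsf{(P)}$ on $H$ with the added constraints $x_e\le1$. By Lemmas~\ref{lem:discard} and~\ref{lem:key}, every $b$-matching has weight at most
\[
\frac1\beta\sum_v\max\{y_v,\phi_v\}+\sum_ez_e\le\frac R\beta\sum_vy_v+\Big(\frac R{2\beta}+1\Big)\sum_ez_e\le\frac R\beta\Big(\sum_vy_v+\sum_ez_e\Big).
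\]
Compute a nearly optimal primal solution $x$. Select each edge independently with probability $(1-\gamma)x_e$, and delete all edges at overfull vertices. By Chebyshev's inequality, a selected edge is deleted with probability at most $r/(\gamma^2b_0)$. Take $\gamma$ small and $b_0\ge r/\gamma^3$.
\end{proof}

\section{A Matching Lower Bound}\label{sec:lb}

\begin{theorem}\label{thm:lb}
For all $r\ge2$ and $0<\eps<1$ there is $c>0$ with the following property. For all large $n$ there is a distribution over streams of unweighted, linear, $r$-partite $r$-uniform hypergraphs on $n$ vertices, on which every randomized single-pass algorithm with $n^{1+c/\log\log n}$ bits has probability $o(1)$ of returning a fractional matching of size at least $\frac1{\alpha_r-\eps}$ times the size of a maximum integral matching.
\end{theorem}

This shows that the ratios in Theorems~\ref{thm:lp} and~\ref{thm:codeg} are optimal. For Theorem~\ref{thm:b}, give every vertex a constant capacity $b$ and repeat each edge $b$ times.

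Here is the plan. Each vertex carries a random walk whose steps are revealed one phase at a time. The final positions of the walks form a small fractional cover of all but a few \emph{special} edges. The special edges contain a large matching, but they cannot be recognized when they arrive.

\subsection{Coupling the Walks}

We use the following result on complete mixability.

\begin{fact}[Wang and Wang \cite{WW}]\label{fact:mix}
Suppose that a distribution has a monotone density on $[u,u']$, and that its mean lies between $u+(u'-u)/r$ and $u'-(u'-u)/r$. Then there are $r$ random variables with this distribution whose sum is constant.
\end{fact}

The next lemma is known \cite{WPY,VW}. We include its short derivation.

\begin{lemma}\label{lem:mix}
There are random variables $Y_1,\dots,Y_r$, each uniform on $(0,1)$, with $\sum_i1/Y_i\ge r\alpha_r$ almost surely.
\end{lemma}

\begin{proof}
For $r=2$ take $Y_2=1-Y_1$. Let $r\ge3$. The function $r\rho\ln\rho-(\rho-1)(\rho+r-1)$ is positive at $\rho=r-1$, because $\ln x>2(x-1)/(x+1)$ for $x>1$. It is negative for large $\rho$. So it has a root $\rho>r-1$. Put $a=1/(\rho+r-1)$ and $a'=\rho a=1-(r-1)a$. Then
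\[
a<\frac1{2(r-1)}\qquad\text{and}\qquad\frac{\ln(a'/a)}{a'-a}=\alpha(\rho)=\frac1{raa'} .
\]
With probability $ra$, draw $s$ uniformly from $(0,a)$, set one uniformly chosen variable to $s$, and set the others to $1-(r-1)s$. The sum $1/s+(r-1)/(1-(r-1)s)$ decreases on $(0,a]$, so it is at least $1/(aa')$.

With the remaining probability $a'-a$, make each variable uniform on $[a,a']$. Its reciprocal has a decreasing density on $[1/a',1/a]$, with mean $1/(raa')=1/a'+(1/a-1/a')/r$. By Fact~\ref{fact:mix} we can make the reciprocals sum to $1/(aa')$.

Each $Y_i$ is uniform on $(0,1)$, and $1/(aa')=r\alpha(\rho)\ge r\alpha_r$.
\end{proof}

Fix a small $\gamma>0$ and an integer $L\ge\max\{r/\gamma,\,r\alpha_r\}$. Let $W$ be the walk on $\{0,\dots,L\}$ that starts at $1$ and is absorbed at $0$ and $L$. From any other state it moves up with probability $1/r$, moves down with probability $1/r$, and otherwise stays. It is a martingale, and it reaches $j\in[L]$ with probability $1/j$. So there is $\ell$ such that its maximum $m(W)$ over times $0,\dots,\ell$ satisfies $\Pr[m(W)\ge j]\ge(1-\gamma)/j$ for all $j\in[L]$. Put $\kappa=(1-\gamma)^2r\alpha_r/L\le1$.

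\begin{lemma}\label{lem:walks}
There are jointly distributed paths $W^1,\dots,W^r$ with $\sum_im(W^i)\ge L$ almost surely, such that the law of each $W^i$ is at most $1/\kappa$ times the law of $W$.
\end{lemma}

\begin{proof}
By stochastic domination we can couple $W$ with a uniform $Y\in(0,1)$ so that $m(W)\ge\min\{L,\lfloor(1-\gamma)/Y\rfloor\}$. Draw $W^i$ from the law of $W$ given $Y=\kappa Y_i$, with the $Y_i$ of Lemma~\ref{lem:mix}. The bound on the law follows. If no $m(W^i)$ equals $L$, then
\[
\sum_im(W^i)\ge\frac{(1-\gamma)\,r\alpha_r}{\kappa}-r=\frac L{1-\gamma}-r\ge L .\qedhere
\]
\end{proof}

\subsection{The Hard Instance}

Fix an integer $T\ge\ell/\gamma$, and let $Q=r^T$ and $\eta=\gamma/(3LTQ)$. All these are constants. The dimension $d$ below tends to infinity.

\paragraph{Labels}
By Hoeffding's inequality there are $N=2^{\Theta(d)}$ vectors $u_1,\dots,u_N\in\{\pm1\}^d$ with $|\langle u_j,u_{j'}\rangle|\le\eta d$ for $j\ne j'$. Let $\mathcal X=\Z_{Qd}^d$. The \emph{$j$-label} of $x\in\mathcal X$ is
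\[
c_j(x)=\big\lfloor(\langle u_j,x\rangle\bmod Qd)/d\big\rfloor\in\Z_Q .
\]
It is uniform when $x$ is uniform, and $c_j(x+gu_j)=c_j(x)+g$ for integers $g$. Call $x$ \emph{$j$-safe} if $\langle u_j,x\rangle\bmod d$ lies in $[Q\eta d,\,d-Q\eta d)$. In that case
\begin{equation}\label{eq:safe}
c_j(x+gu_{j'})=c_j(x)\qquad\text{for all }j'\ne j\text{ and }0\le g<Q .
\end{equation}
For large $d$, at most a $3Q\eta$ fraction of the points are not $j$-safe.

\paragraph{Strategies}
Consider the $r$-ary tree of depth $T$ whose nodes at depth $t$ are the residues modulo $r^t$. Its leaves are the elements of $\Z_Q$. A \emph{strategy} $\xi$ chooses, at every internal node, one child marked \emph{up} and a different child marked \emph{down}.

A strategy $\xi$, a \emph{delay} $\theta\in\{0,\dots,T-1\}$ and a leaf $\omega$ determine states $S_0,\dots,S_T$ as follows. We set $S_t=1$ for $t\le\theta$. For $t>\theta$, the state stays fixed if it is $0$ or $L$. Otherwise it rises by one if the node $\omega\bmod r^t$ is marked up, falls by one if that node is marked down, and stays if it is unmarked. We write $S(\xi,\theta,\omega)$ for the final state $S_T$. For fixed $\omega$ and uniform $\xi$, the sequence of states is the walk $W$ delayed by $\theta$.

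\paragraph{Vertices}
The set $V$ consists of all tuples $v=(i,\theta,\xi,x_1,\dots,x_T)$, where $i\in[r]$ is the \emph{part}, $\theta$ is a delay, $\xi$ is a strategy, and $x_t\in\mathcal X$. Draw hidden indices $J=(J_1,\dots,J_T)$ uniformly from $[N]^T$. Define
\[
o_t(v)=\sum_{s<t}r^{s-1}c_{J_s}(x_s)\in\Z_Q,\qquad\omega(v)=o_{T+1}(v).
\]
The \emph{profile} of $v$ is its delay together with its sequence of states at the leaf $\omega(v)$. For every $J$, a uniform vertex of any part has the profile of the walk $W$ with an independent uniform delay.

\paragraph{Candidate Edges}
A \emph{candidate} consists of a \emph{phase} $t\in[T]$, a \emph{direction} $j\in[N]$, and vertices $v_i=(i,\theta_i,\xi_i,x^i_1,\dots,x^i_T)$ for $i\in[r]$, such that
\[
x^i_s=x^1_s\ \text{ for all }s>t,\qquad x^i_t=x^1_t+g_iu_j\ \text{ for some }g_i\in\{0,\dots,Q-1\}.
\]
It is \emph{admissible} if
\begin{equation}\label{eq:adm}
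\sum_{i=1}^rS\big(\xi_i,\theta_i,\,o_t(v_i)+r^{t-1}z\big)\ge L\qquad\text{for every }z\in\Z_Q .
\end{equation}
It is \emph{special} if $j=J_t$. Note that admissibility in phase $t$ depends only on $J_1,\dots,J_{t-1}$.

\subsection{Analysis of the Instance}

Throughout this subsection $J$ is fixed.

\begin{lemma}\label{lem:cov}
There is $y\ge0$ with $\sum_vy_v\le(1+\gamma)|V|/L$ such that $\sum_iy_{v_i}\ge1$ for every admissible candidate that is not special.
\end{lemma}

\begin{proof}
Set $y_v=1$ if some coordinate $x_t$ of $v$ is not $J_t$-safe. This affects at most a $3TQ\eta=\gamma/L$ fraction of $V$. Otherwise set $y_v=S(\xi,\theta,\omega(v))/L$. The final state averages to $1$ over $V$, since $W$ is a martingale. This proves the bound on the sum.

Consider an admissible candidate of phase $t$ and direction $j\ne J_t$. We may assume that all its vertices fall under the second case. By \eqref{eq:safe}, the labels $c_{J_t}(x^i_t)$ are equal for all $i$. The later coordinates are equal too. So $\omega(v_i)=o_t(v_i)+r^{t-1}z$ for a common $z$, and \eqref{eq:adm} applies.
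\end{proof}

Special candidates, in contrast, can join vertices with arbitrary futures.

\begin{lemma}\label{lem:special}
Let $\Gamma_1,\dots,\Gamma_r$ be profiles that occur in $V$. Suppose that their delays are at most $t-1$ and that their states at time $t-1$ sum to at least $L$. Then there is a random admissible special candidate of phase $t$ whose $i$th vertex is uniform among the vertices of part $i$ with profile $\Gamma_i$.
\end{lemma}

\begin{proof}
Give $v_i$ the delay of $\Gamma_i$. Choose $x^i_1,\dots,x^i_{t-1}$ uniformly, which determines $o_i=o_t(v_i)$. Let $\mathcal T_i$ be the subtree rooted at the node $o_i\bmod r^{t-1}$. At the nodes outside $\mathcal T_i$, choose $\xi_i$ uniformly subject to the states agreeing with $\Gamma_i$ up to time $t-1$ on the way to that root.

\emph{Coupling the strategies.} The maps $z\mapsto o_i+r^{t-1}z$ identify all the trees $\mathcal T_i$ with one tree. We fill in this tree from the root down. At a node, the states of all $r$ walks are already determined. Let $i_1,\dots,i_k$ be the walks that are not absorbed. Take a fresh uniform ordering $\psi_1,\dots,\psi_r$ of the children. If $k\ge2$, walk $i_h$ marks $\psi_h$ up and $\psi_{h+1}$ down, where $\psi_{k+1}$ is read as $\psi_1$. In all other cases a walk marks $\psi_1$ up and $\psi_2$ down.

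The sum of the states remains at least $L$. Indeed, this is clear once some state equals $L$. Until then we have $k\ge2$, and in every child either no walk moves, or one rises and one falls. So \eqref{eq:adm} holds. Moreover, given all earlier choices, the pair that each walk marks at a node is uniform. Hence each $\xi_i$, considered alone, is uniform on $\mathcal T_i$.

\emph{The remaining coordinates.} Choose $x^1_t$, the common coordinates $x_{t+1},\dots,x_T$, and $g_2,\dots,g_r$ independently and uniformly. Put $g_1=0$ and $x^i_t=x^1_t+g_iu_{J_t}$. This gives an admissible special candidate. We have $\omega(v_i)=o_i+r^{t-1}z_i$, where
\[
z_i=c_{J_t}(x^i_t)+\sum_{s>t}r^{s-t}c_{J_s}(x_s)\in\Z_Q .
\]
Since $z_i=z_1+g_i$, the $z_i$ are independent and uniform. Given all of them, the tuple $(x^i_t,x_{t+1},\dots,x_T)$ is uniform among the tuples that produce the value $z_i$. So $v_i$ is uniform among the vertices of part $i$ that agree with $\Gamma_i$ in delay and in the states up to time $t-1$.

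Finally, condition on the event that every $v_i$ has profile $\Gamma_i$. Given the strategies and the first $t-1$ coordinates, the requirement on $v_i$ is a condition on $z_i$ alone. Its probability is positive and does not depend on what is given, because every strategy has one up child and one down child at each node. So the requirements on the other vertices do not affect the law of $v_i$.
\end{proof}

\begin{lemma}\label{lem:frac}
The admissible special candidates have a fractional matching of size at least $(1-\gamma)^3\alpha_r|V|/L$.
\end{lemma}

\begin{proof}
Draw $W^1,\dots,W^r$ from Lemma~\ref{lem:walks}. Let $\tau_i\le\ell$ be the first time at which $W^i$ equals $m(W^i)$. Independently draw $\tau$ uniformly from $\{\ell,\dots,T-1\}$, and delay $W^i$ by $\tau-\tau_i$. The resulting profiles $\Gamma_i$ have states $m(W^i)$ at time $\tau$. Draw a candidate of phase $\tau+1$ from Lemma~\ref{lem:special}.

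Given $W^i$, each delay has probability at most $1/(T-\ell)\le1/((1-\gamma)T)$. So the law of $\Gamma_i$ is at most $1/((1-\gamma)\kappa)$ times the law of the profile of a uniform vertex. Each vertex therefore lies in the candidate with probability at most $r/((1-\gamma)\kappa|V|)$. Dividing the distribution of the candidate by this number gives a fractional matching of size $(1-\gamma)\kappa|V|/r$, which is the claimed value.
\end{proof}

\subsection{The Space Bound}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
\emph{A linear hypergraph.} Let $C$ be a constant such that Corollary~\ref{cor:round} applies with $\delta=1/C$. Both $|V|$ and the number of candidates are $2^{O(d\log d)}$. So we can take $d=\Theta(\log n/\log\log n)$ such that $|V|$, and $C$ times the number of candidates, are at most $n^{1/4}$. Choose a prime $p$ with $n/2\le|V|p\le n$. The vertex set is $V\times\Z_p$, of size $n'=|V|p$, together with $n-n'$ isolated vertices.

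Before drawing $J$, assign to each candidate $C$ \emph{slopes} in $\Z_p$, so that no slope is used twice. A candidate $(v_1,\dots,v_r)$ gives the edges
\[
\{(v_i,\,s+i\sigma):i\in[r]\},\qquad s\in\Z_p,\quad\sigma\text{ one of its slopes}.
\]
Two vertices of an edge determine $\sigma$, hence the candidate, and then $s$. So the hypergraph is linear. Edges inherit the phase, direction, admissibility and specialness of their candidate.

By Lemma~\ref{lem:cov}, the admissible edges that are not special have a fractional cover of size $(1+\gamma)n'/L$. Give each edge $1/C$ of the value of its candidate in Lemma~\ref{lem:frac}. By Corollary~\ref{cor:round}, for every $J$ the admissible edges contain a matching of size at least $(1-\gamma)^4\alpha_rn'/L$.

\emph{The stream.} Every edge has an independent bit that \emph{keeps} it with probability $1-\gamma$. The stream lists the kept admissible edges phase by phase, in a fixed order within each phase. With probability $1-o(1)$ it contains a matching of size at least
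\begin{equation}\label{eq:opt}
(1-2\gamma)(1-\gamma)^4\alpha_rn'/L .
\end{equation}

\emph{Few special edges are found.} Consider an algorithm with at most $n\sqrt N=n^{1+\Omega(1/\log\log n)}$ bits, and fix a phase $t$. Let $\Pi$ be its memory after this phase, and let $\mathbf b_j$ be the bits of the edges of phase $t$ and direction $j$. Let $\mathbf Z$ consist of the algorithm's randomness, the indices $J_s$ for $s\ne t$, and the bits of all other phases. Then $\Pi$ is a function of $\mathbf Z,\mathbf b_1,\dots,\mathbf b_N$. These variables and $J_t$ are mutually independent, so
\[
I(\mathbf b_{J_t};\Pi\mid\mathbf Z,J_t)=\frac1N\sum_jI(\mathbf b_j;\Pi\mid\mathbf Z)\le\frac{H(\Pi)}N=o(n).
\]
The output is a function of $(\Pi,\mathbf Z,J_t)$. Let $\mathcal A_t$ be the event that its support has at least $k=\gamma n'/(LT)$ special edges of phase $t$, and that all of them are kept. If $\mathbf b_{J_t}$ were replaced by an independent copy after the output is fixed, this event would have probability at most $(1-\gamma)^k\le2^{-\gamma k}$. The data processing inequality for relative entropy now gives
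\[
\Pr[\mathcal A_t]\cdot\gamma k\le I(\mathbf b_{J_t};\Pi\mid\mathbf Z,J_t)+1=o(n).
\]
Since $k=\Omega(n)$ and $T$ is constant, with probability $1-o(1)$ no event $\mathcal A_t$ occurs.

In that case a valid output uses at most $\gamma n'/L$ special edges, each with value at most one. Its value on the other edges is at most the size of the fractional cover. Its total size is thus at most $(1+2\gamma)n'/L$. For small $\gamma$, the quantity \eqref{eq:opt} exceeds this by a factor greater than $\alpha_r-\eps$.
\end{proof}

\section{Conclusions and Future Work}

The single-pass threshold for $r$-sparse packing programs is exactly $1/\alpha_r$, and neither weights nor general coefficients change it. The same threshold holds for hypergraph matchings with bounded codegrees and for $b$-matchings with large capacities. For these problems the ratio $1/r$ of local ratio is optimal only when $r=2$.

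Three questions remain. First, we have not determined the threshold for integral matchings with unit capacities and unbounded codegrees, where our lower bound and local ratio place the best factor between $\alpha_r$ and $r$. Second, the post-processing in Theorem~\ref{thm:codeg} takes exponential time, and we do not know how much of its guarantee survives in polynomial time. Third, our hard instances do not have the special structure of $k$-disjoint matchings, so Theorem~\ref{thm:lb} does not show that $1/\alpha_3$ is optimal for color-dependent weights.

\end{document}
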